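# MAXIMUM CUTS OF SPARSE RANDOM GRAPHS AND GAUSSIAN APPROXIMATION OF LÉVY SPIN GLASSES

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the maximum cut of the Erdős–Rényi graph with average degree $d$. We prove that, for every $d$, it is asymptotically determined by the ground state energy of the spin glass with random signs on the same graph.

We then regard the couplings of this spin glass as increments of a Lévy process. We show that replacing the jumps by Gaussian variables can only raise the energy, and we estimate the gain. It follows that the formula $d/4+P_*\sqrt{d/4}$ of Dembo-Montanari-Sen [6] is an upper bound for every $d$, and that its error lies between $cd^{-1/2}$ and $Cd^{-1/4}$ for $d\ge1$. In particular the error tends to zero.

## 1. INTRODUCTION

Let $\nu$ be a finite measure on $\mathbb R\setminus\{0\}$ with bounded support, and let $n\ge2$. To each pair $i<j$ in $\{1,\dots,n\}$ attach an independent Poisson measure with intensity $\nu/n$. We call its atoms the *jumps* of the pair and write $J_{ij}=J_{ji}$ for their sum. Thus $J_{ij}$ is the value at time $1/n$ of a compound Poisson process with Lévy measure $\nu$. For $\sigma\in\{-1,1\}^n$ and $\beta>0$, set

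$$H(\sigma)=\sum_{i<j}J_{ij}\sigma_i\sigma_j,\qquad f_n(\beta,\nu)=\frac1{\beta n}\mathbb E\log\sum_\sigma e^{\beta H(\sigma)},\qquad e_n(\nu)=\frac1n\mathbb E\max_\sigma H(\sigma).$$

We always have

$$0\le f_n(\beta,\nu)-e_n(\nu)\le\beta^{-1}\log 2. \tag{1}$$

For symmetric $\nu$ this is the Viana-Bray model, and $f_n,e_n$ have limits $f(\beta,\nu)$, $e(\nu)$, see Guerra-Toninelli [10]. Taking instead for $J_{ij}$ the value at time $1/n$ of a Brownian motion gives the Sherrington-Kirkpatrick (SK) model. We denote its limits by $f_{SK}(\beta)$ and $P_*\simeq0.7632$.

Let $\mathrm{mc}(d)$ be the limit of $n^{-1}\mathbb E[\mathrm{MaxCut}(G(n,d/n))]$, which exists by Bayati-Gamarnik-Tetali [2]. The graph $G(n,d/n)$ and its Poisson version can be coupled so as to differ by $O(1)$ edges on average. Hence

$$\mathrm{mc}(d)=\frac d4+\frac12\lim_n e_n(d\,\delta_{-1}). \tag{2}$$

We address two questions. Does the limit in (2) change when the edges receive random signs? How far is it from its Gaussian approximation? The answers are stated in Sections 2 and 3.

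The second question is in the spirit of the work of Fournier [7] on Lévy-driven S.D.E.s. He replaces small jumps by Gaussian variables of the same variance and controls the error by the fourth moment of the Lévy measure. His key estimate comes from cutting a Lévy increment into i.i.d. pieces and applying a theorem of Rio [16]. We consider a similar Gaussian replacement for the field felt by one vertex, which is also a Lévy increment. Rio's coupling is not available here, since the field has to be approximated at exponentially many configurations at once. We use the observation that splitting the field into *two* i.i.d. pieces yields exact inequalities. This is explained in Section 4.

## 2. MAXIMUM CUTS

Coppersmith-Gamarnik-Hajiaghayi-Sorkin [5] showed that $\mathrm{mc}(d)-d/4$ is of order $\sqrt d$. Dembo-Montanari-Sen [6] identified the constant:

$$\mathrm{mc}(d)=\frac d4+P_*\sqrt{\frac d4}+o(\sqrt d). \tag{3}$$

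Optimizing the temperature in their argument gives a remainder $O(d^{1/3})$; see Panchenko [14] for this rate in the $K$-sat model. We know of no earlier estimate showing that the remainder is bounded, nor of any result on its sign.

The physics literature makes two finer predictions, mostly formulated for graphs of fixed degree.

First, the antiferromagnet and the spin glass should have exactly the same energy at every degree, see Zdeborová-Boettcher [20]. To our knowledge, this was established only in the high temperature region, where both free energies are explicit (see [4, 10]), and asymptotically for large $d$ through (3).

Second, (3) should have no constant term. Computations with finitely many steps of replica symmetry breaking do produce such a term, see Goldschmidt-De Dominicis [9]. Parisi-Tria [15] argued that it disappears under full symmetry breaking.

### 2.1. Main results

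We prove both predictions for the Erdős–Rényi graph. Write $\bar\nu(A)=(\nu(A)+\nu(-A))/2$.

**Theorem 1.** *Assume that $\nu$ is carried by $(-\infty,0)$. Then $f_n(\beta,\nu)\to f(\beta,\bar\nu)$ for all $\beta>0$, and $e_n(\nu)\to e(\bar\nu)$. In particular, for all $d>0$,*

$$\mathrm{mc}(d)=\frac d4+\frac12\,e\Big(\frac d2(\delta_{-1}+\delta_1)\Big).$$

**Theorem 2.** *For all $d>0$, we have $\mathrm{mc}(d)\le d/4+P_*\sqrt{d/4}$. There are universal constants $c,C>0$ such that, for all $d\ge1$,*

$$c\,d^{-1/2}\le\frac d4+P_*\sqrt{\frac d4}-\mathrm{mc}(d)\le C\,d^{-1/4}.$$

### 2.2. Discussion

In Theorem 1, the bound of the antiferromagnet by the spin glass is a routine use of the interpolation method of Franz-Leone [8]. The new part is the opposite bound.

Theorem 2 determines $\mathrm{mc}(d)$ up to $o(1)$, but it does not give the exact order of the remainder. We expect $d^{-1/2}$ and have not been able to prove it. We also do not treat regular graphs or the minimum bisection, which are part of the conjecture in [20].

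## 3. GAUSSIAN APPROXIMATION

Set

$$m_k(\nu)=\int|z|^k\nu(dz),\qquad\Psi_\nu(\xi)=\int(1-\cos\xi z)\,\nu(dz),\qquad\mu_\epsilon=\frac{\delta_{-\epsilon}+\delta_\epsilon}{2\epsilon^2}.$$

The description of diluted models by Lévy processes appears in Starr-Vermesi [17], who prove continuity estimates with respect to the law of the couplings. We show that the free energy is monotone in the Lévy-Khintchine exponent.

**Theorem 3.** *Let $\nu_0,\nu_1$ be symmetric, with $\Psi_{\nu_0}\le\Psi_{\nu_1}$ on $\mathbb R$. Then $f(\beta,\nu_0)\le f(\beta,\nu_1)$ for all $\beta>0$, and $e(\nu_0)\le e(\nu_1)$.*

Among exponents with a given variance, the Brownian one is the largest. This leads to the following estimates.

**Theorem 4.** *Let $\nu$ be symmetric with $m_2(\nu)=1$.*

*(i) We have $f(\beta,\nu)\le f_{SK}(\beta)$ for all $\beta>0$, and $e(\nu)\le P_*$.*

*(ii) If $\nu$ is carried by $[-1,1]$, then $e(\nu)\le P_*-c\,m_4(\nu)$.*

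*(iii) For all $\epsilon\in(0,1]$, we have $e(\mu_\epsilon)\ge P_*-C\epsilon^{3/2}$.*

*The constants $c,C>0$ are universal.*

The measure $\mu_\epsilon$ is the example used in [7, Section 4], where the Wasserstein error of the Gaussian replacement is shown to be of order $\epsilon$. An error of that order in (iii) would give a bounded remainder in (3). To go below it, we use a specific property of the SK model: its entropy is $O(\beta^{-2})$, see Section 6.

From now on, $c$ and $C$ are positive universal constants that may change from line to line.

## 4. SPLITTING RESULTS

We write $\langle\cdot\rangle$ for the Gibbs average at inverse temperature $\beta$. We set $\phi(x)=\beta^{-1}\log\cosh\beta x$ and define $h$ by $\tanh\beta h=\langle\sigma_1\sigma_2\rangle$. The first two lemmas are standard.

**Lemma 5.** *Let $\nu_t=(1-t)\nu_0+t\nu_1$. With $h$ computed in the model $\nu_t$,*

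$$\frac d{dt}f_n(\beta,\nu_t)=\frac{n-1}{2n}\int\mathbb E[\phi(h+z)-\phi(h)]\,(\nu_1-\nu_0)(dz).$$

*Proof.* The derivative of the mean of a Poisson functional with respect to the intensity is the integrated effect of adding one atom, see [12, Chapter 19]. Adding a jump $z$ to the pair $(1,2)$ increases $\beta^{-1}\log\sum e^{\beta H}$ by $\beta^{-1}\log\langle e^{\beta z\sigma_1\sigma_2}\rangle=\phi(h+z)-\phi(h)$, which is bounded by $|z|$ in absolute value. All pairs play the same role. $\square$

**Lemma 6.** *Consider a random Gibbs measure whose law is invariant under the permutations of $N\ge2$ of its spins $\sigma_1,\dots,\sigma_N$. Then $\mathbb E[\langle\sigma_1\sigma_2\rangle^k]\ge-1/(N-1)$ for all $k\ge1$.*

*Proof.* With $k$ independent replicas $\sigma^1,\dots,\sigma^k$,

$$0\le\mathbb E\Big\langle\Big(\sum_{i=1}^N\sigma_i^1\cdots\sigma_i^k\Big)^2\Big\rangle=N+N(N-1)\,\mathbb E[\langle\sigma_1\sigma_2\rangle^k].\qquad\square$$

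In the rest of this section, $\nu$ is symmetric. Let $\langle\cdot\rangle_0$ be the Gibbs average of the system formed by the spins $3,\dots,n$ alone. For a function $X$ of these spins, put

$$M(X)=\beta^{-1}\log\langle\cosh\beta X\rangle_0.$$

Let $X_a(\sigma)=\sum_{j\ge3}J_{aj}\sigma_j$ for $a=1,2$. Summing over the two possible values of $(\sigma_1,\sigma_2)$ with a given product, we find

$$h=J_{12}+h_0,\qquad h_0=\tfrac12\big[M(X_1+X_2)-M(X_1-X_2)\big]. \tag{4}$$

List the jumps of the pairs $(a,j)$ with $a\in\{1,2\}$ and $j\ge3$. Of the $l$-th jump, record only the endpoint $u_l\ge3$ and the absolute value $z_l$. Let $\mathcal G$ be generated by this list and by the couplings between the spins $3,\dots,n$.

**Lemma 7.** *Conditionally on $\mathcal G$, the fields $X_1+X_2$ and $X_1-X_2$ are independent, and both are distributed as $\sum_l\varepsilon_lz_l\sigma_{u_l}$ with i.i.d. uniform signs $\varepsilon_l$. Consequently, with $X=X_1+X_2$ and $\varphi(\eta)=\mathbb E[e^{i\eta M(X)}\mid\mathcal G]$,*

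$$S_{n,\nu}(\xi):=\mathbb E[e^{i\xi h_0}]=\mathbb E\big[|\varphi(\xi/2)|^2\big]\ge0.$$

*Proof.* Given $\mathcal G$, each jump independently chooses its vertex $a$ and its sign $s$, uniformly among the four possibilities. It enters $(X_1+X_2,X_1-X_2)$ with the signs $(s,s)$ if $a=1$, and $(s,-s)$ if $a=2$. This pair of signs is uniform on $\{-1,1\}^2$. The formula then follows from (4). $\square$

Let $K(y)=y/(2\sinh(\pi y/2))$. This function is positive, even, nonincreasing on $\mathbb R_+$ and exponentially decaying.

**Proposition 8.** *Let $\nu_0,\nu_1$ be symmetric and $\nu_t=(1-t)\nu_0+t\nu_1$. As $n\to\infty$,*

$$f_n(\beta,\nu_1)-f_n(\beta,\nu_0)=\frac12\int_0^1\!\!\int_{\mathbb R}K(\xi/\beta)\,S_{n,\nu_t}(\xi)\,\frac{\Psi_{\nu_1}(\xi)-\Psi_{\nu_0}(\xi)}{\xi^2}\,d\xi\,dt+O(1/n).$$

*Proof.* We have $\phi''(x)=\beta\cosh^{-2}(\beta x)=\int K(\xi/\beta)e^{i\xi x}d\xi$. Integrating twice gives

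$$\frac{\phi(x+z)+\phi(x-z)}2-\phi(x)=\int K(\xi/\beta)\,e^{i\xi x}\,\frac{1-\cos\xi z}{\xi^2}\,d\xi.$$

We insert this in Lemma 5, using the symmetry of $\nu_1-\nu_0$. Since $\mathbb P(J_{12}\ne0)=O(1/n)$ and $\phi$ is $1$-Lipschitz, replacing $h$ by $h_0$ costs $O(1/n)$. $\square$

*Proof of Theorem 3.* By Lemma 7, the integrand in Proposition 8 is nonnegative. Let $n\to\infty$, and then let $\beta\to\infty$ using (1). $\square$

## 5. PROOF OF THEOREM 1

By (1) and (2), it suffices to show that $f_n(\beta,\nu)-f_n(\beta,\bar\nu)\to0$ for fixed $\beta$. In this section, the constants in $O(\cdot)$ depend only on $\beta$ and $\nu$.

*Step 1. The upper bound.* Apply Lemma 5 with $\nu_0=\bar\nu$ and $\nu_1=\nu$. The derivative equals

$$\frac{n-1}{4n}\int\mathbb E[\phi(h+z)-\phi(h-z)]\,\nu(dz).$$

For $z<0$ and $\theta=\tanh\beta z\in(-1,0)$, Lemma 6 gives

$$\mathbb E[\phi(h+z)-\phi(h-z)]=\frac2\beta\sum_{k\text{ odd}}\frac{\theta^k}k\,\mathbb E[\langle\sigma_1\sigma_2\rangle^k]\le\frac{2|z|}{n-1}.$$

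Hence $f_n(\beta,\nu)\le f_n(\beta,\bar\nu)+O(1/n)$.

*Step 2. Intermediate systems.* For the lower bound, we randomize the signs one vertex at a time. Fix $r\ge1$. For $0\le a\le n$, *system $a$* has the main vertices $1,\dots,n$ and $r$ auxiliary vertices, with the following independent couplings.

- A pair $i<j$ of main vertices has intensity $\bar\nu/n$ if $i\le a$, and $\nu/n$ otherwise.
- A pair formed by an auxiliary vertex and a main vertex $i$ has intensity $\bar\nu/(2n)$ if $i\le a$, and $\nu/(2n)$ otherwise.
- Auxiliary vertices do not interact with each other.

An auxiliary vertex is thus one half of a main vertex. Let $A_a$ be the expected logarithm of the partition function of system $a$. Deleting the auxiliary vertices shows that

$$A_0=\beta nf_n(\beta,\nu)+O(r),\qquad A_n=\beta nf_n(\beta,\bar\nu)+O(r). \tag{5}$$

*Step 3. Splitting a vertex.* Fix $1\le a\le n$. In systems $a-1$ and $a$, delete the couplings between the vertex $a$ and the auxiliary vertices. This changes $A_{a-1}$ and $A_a$ by $O(r/n)$. The two resulting systems differ only in the intensity of the pairs $(a,j)$ with $j>a$.

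Now remove the vertex $a$ and add two more auxiliary vertices $p,p'$. In this new system, each of the $r+2$ auxiliary vertices is coupled to $i<a$ with intensity $\bar\nu/(2n)$ and to $i>a$ with intensity $\nu/(2n)$. They are therefore exchangeable. Let $Z_\pm$ be the partition function of the new system restricted to $\sigma_p\sigma_{p'}=\pm1$.

Under the restriction $\sigma_p=\sigma_{p'}$, the two vertices act as one, with couplings $J_{pi}+J_{p'i}$. These have intensity $\bar\nu/n$ for $i<a$ and $\nu/n$ for $i>a$, as in system $a-1$.

Under the restriction $\sigma_p=-\sigma_{p'}$, the couplings are $J_{pi}-J_{p'i}$. These have intensity $\bar\nu/n$ for all $i$, as in system $a$.

Writing $\rho=\langle\sigma_p\sigma_{p'}\rangle$ for the correlation in the new system, we obtain

$$A_{a-1}-A_a=\mathbb E\log\frac{Z_+}{Z_-}+O(r/n)=2\,\mathbb E\Big[\sum_{k\text{ odd}}\frac{\rho^k}k\Big]+O(r/n). \tag{6}$$

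*Step 4. Conclusion.* Let $W$ be the sum of the absolute values of the jumps attached to $p$. Flipping $\sigma_p$ changes the energy by at most $2W$, so that $|\rho|\le\tanh\beta W$. The variable $W$ is stochastically dominated by $W_*$, the sum of the absolute values of the atoms of a Poisson measure with intensity $\nu$. Set

$$\eta(k_0)=\mathbb E\Big[\sum_{k>k_0,\ k\text{ odd}}k^{-1}\tanh^k(\beta W_*)\Big].$$

The sum is bounded by the integrable variable $\beta W_*$, so $\eta(k_0)\to0$ as $k_0\to\infty$. For the terms $k\le k_0$ in (6), we use Lemma 6 with $N=r+2$. This gives

$$A_{a-1}-A_a\ge-\frac{2k_0}{r+1}-2\eta(k_0)-O(r/n).$$

Summing over $a$ and using (5),

$$\liminf_n\big[f_n(\beta,\nu)-f_n(\beta,\bar\nu)\big]\ge-\frac2\beta\Big(\frac{k_0}{r+1}+\eta(k_0)\Big).$$

It remains to let $r\to\infty$, and then $k_0\to\infty$. $\square$

## 6. THE ENTROPY OF THE SK MODEL

Thouless-Anderson-Palmer [19] predicted that the entropy of the SK model is of order $\beta^{-2}$ at low temperature. We need the upper bound. Knowing no reference for it, we derive it from the Parisi formula.

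**Proposition 9.** *For all $\beta>1$, we have $P_*\le f_{SK}(\beta)\le P_*+C\beta^{-3}$.*

We first recall what is needed. For a probability measure $\pi$ on $[0,1]$, let $\zeta_t=\pi([0,t])$ and let $u$ solve

$$\partial_tu+\tfrac{\beta^2}2(u_{xx}+\zeta_tu_x^2)=0,\qquad u(1,x)=\log(2\cosh x).$$

The function $u(t,\cdot)$ is even, convex and smooth, its derivatives are bounded, and Itô's formula applies to $u,u_x,u_{xx}$, see [1, 11]. By Talagrand [18],

$$P(\beta):=\beta f_{SK}(\beta)=\min_\pi\Big\{u(0,0)-\frac{\beta^2}2\int_0^1t\zeta_t\,dt\Big\}.$$

Fix a minimizer $\pi$ and let $Q=\int t^2\pi(dt)$. By Panchenko [13], $P'(\beta)=\beta(1-Q)/2$.

Let $dY_t=\beta^2\zeta_tu_x(t,Y_t)dt+\beta\,dB_t$ with $Y_0=0$, and set $\Gamma_t=\mathbb E[u_x(t,Y_t)^2]$. By Jagannath-Tobasco [11, Proposition 1.1], the function $t\mapsto\int_t^1(\Gamma_v-v)dv$ attains its minimum at every point of the support of $\pi$. Moreover, at every such point,

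$$\Gamma_t=t,\qquad\beta^2\,\mathbb E[u_{xx}(t,Y_t)^2]\le1. \tag{7}$$

*Proof of Proposition 9.* The first inequality follows from (1). Since $P$ is convex, $P'(\beta)\le P_*$. It thus suffices to prove that $P-\beta P'\le C\beta^{-2}$.

Let $q$ be the largest point of the support of $\pi$. Then $u(q,x)=\log(2\cosh x)+\beta^2(1-q)/2$. By (7) and since $\beta>1$, we have $q>0$.

*Step 1.* Let $s(x)=\log(2\cosh x)-x\tanh x$. We show that

$$P-\beta P'=\mathbb E[s(Y_q)]-\beta^2(1-q)^2/4. \tag{8}$$

For $t$ in the support, $\int_t^q(\Gamma_v-v)dv=0$. Integrating against $\pi(dt)$, we get

$$\int_0^q\zeta_t\Gamma_t\,dt=\int_0^q\zeta_t\,t\,dt=\frac{q^2-Q}2.$$

Itô's formula applied to $u(t,Y_t)$ then gives

$$u(0,0)=\mathbb E[u(q,Y_q)]-\beta^2(q^2-Q)/4.$$

Next, $u_x(t,Y_t)$ is a martingale with differential $\beta u_{xx}dB_t$, and $u_{xx}(t,Y_t)$ has drift $-\beta^2\zeta_tu_{xx}^2$. Hence $\frac d{dt}\mathbb E[u_{xx}(t,Y_t)]=-\zeta_t\Gamma'_t$. At time $q$ we have $u_{xx}+u_x^2=1$. Integrating by parts and using (7), we find for $t\le q$

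$$\mathbb E[u_{xx}(t,Y_t)]+\zeta_t\Gamma_t=1-\int_{(t,q]}v\,\pi(dv).$$

Therefore

$$\mathbb E[Y_q\tanh Y_q]=\beta^2\int_0^q\big(\mathbb E[u_{xx}(t,Y_t)]+\zeta_t\Gamma_t\big)dt=\beta^2(q-Q).$$

Since $\int_0^1t\zeta_tdt=(1-Q)/2$, we arrive at

$$P=\mathbb E[s(Y_q)]+\beta^2\Big(q-Q+\frac{1-q}2-\frac{q^2-Q}4-\frac{1-Q}4\Big).$$

Subtracting $\beta P'=\beta^2(1-Q)/2$ yields (8).

*Step 2.* By Girsanov's theorem and Itô's formula, the density of the law of $(Y_t)_{t\le q}$ with respect to that of $(w_t)_{t\le q}=(\beta B_t)_{t\le q}$ is

$$\exp\Big(\int_0^q\zeta_t\,d[u(t,w_t)]\Big)=\exp\Big(u(q,w_q)-\int u(t,w_t)\,\pi(dt)\Big).$$

So $Y_q$ has a density of the form $g(x)\cosh x$, where $g(x)$ is a constant multiple of

$$e^{-x^2/(2\beta^2q)}\,\mathbb E\exp\Big(-\int u\big(t,b_t+tx/q\big)\pi(dt)\Big)$$

and $b$ is the bridge of $w$ on $[0,q]$. The function $g$ is even. It is also log-concave: this is Prékopa's theorem if the integral is a finite sum, and the general case follows by approximation. Hence $g$ is nonincreasing on $\mathbb R_+$.

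Since $s(x)\le C(1+|x|)e^{-2|x|}$, we deduce that

$$\mathbb E[s(Y_q)]\le C\int_0^\infty(1+x)e^{-x}g(x)\,dx\le C\int_0^1g(x)\,dx\le C\,\mathbb E[\cosh^{-4}Y_q].$$

As $u_{xx}(q,x)=\cosh^{-2}x$, the last term is at most $C\beta^{-2}$ by (7). Together with (8), this ends the proof. $\square$

## 7. PROOFS OF THEOREMS 4 AND 2

### 7.1. Halving the jumps

Let $\nu$ be symmetric with $m_2(\nu)=1$, and let $\nu'$ be the image of $4\nu$ under $z\mapsto z/2$. Then $m_2(\nu')=1$, $m_4(\nu')=m_4(\nu)/4$ and

$$0\le\Psi_{\nu'}(\xi)-\Psi_\nu(\xi)=2\int\big(1-\cos(\xi z/2)\big)^2\nu(dz)\le\xi^4m_4(\nu). \tag{9}$$

The couplings are symmetric, with variance $1/n$ and fourth moment $m_4(\nu)/n+3/n^2$. The fourth derivative of $\beta^{-1}\log\s e^{\beta H}$ in one coupling is at most $C\beta^3$ in absolute value. Lindeberg's method, as in Carmona-Hu [3], thus gives $|f(\beta,\nu)-f_{SK}(\beta)|\le C\beta^3m_4(\nu)$. Consequently, the successive halvings $\nu^{(j)}$ of $\nu$ satisfy

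$$f(\beta,\nu^{(j)})\longrightarrow f_{SK}(\beta)\quad\text{as }j\to\infty. \tag{10}$$

*Proof of Theorem 4 (i) and (ii).* By (9) and Theorem 3, $f(\beta,\nu^{(j)})$ is nondecreasing in $j$. So (i) follows from (10) and (1).

For (ii), let $\nu_t=(1-t)\nu+t\nu'$ and use the notation of Lemma 7 in the model $\nu_t$. Changing $\varepsilon_l$ changes $M(X)$ by at most $2z_l$. By the Efron-Stein inequality,

$$\mathbb E[h_0^2]=\tfrac12\mathbb E[\mathrm{Var}(M(X)\mid\mathcal G)]\le\tfrac12\mathbb E\sum_lz_l^2\le1.$$

Hence $S_{n,\nu_t}(\xi)\ge1/2$ for $|\xi|\le1$. For such $\xi$, the middle term of (9) is at least $c\xi^4m_4(\nu)$, and $K(\xi/\beta)\ge K(1)$ when $\beta\ge1$. The other values of $\xi$ contribute a nonnegative amount in Proposition 8. We obtain

$$f_{SK}(\beta)\ge f(\beta,\nu')\ge f(\beta,\nu)+c\,m_4(\nu)$$

for all $\beta\ge1$, and we let $\beta\to\infty$. $\square$

### 7.2. Decay of $S_{n,\nu}$

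In this subsection, $\epsilon\in(0,1]$ and $1\le\beta\le\epsilon^{-1/2}$. The measure $\nu$ is symmetric and carried by $[-\epsilon,\epsilon]$, with $m_2(\nu)=1$ and total mass at most $4\epsilon^{-2}$. Note that $m_4(\nu)\le\epsilon^2$ and $\beta\epsilon\le1$. The integer $n$ is larger than some $n_0(\epsilon)$, and $X=X_1+X_2$.

**Lemma 10.** *We have $\mathbb E[M(2X)^2]\le C$.*

*Proof.* We divide the argument into three steps.

*Step 1.* Consider $N=n+18$ spins with couplings of intensity $\nu/n$, and the local fields $U_i(\sigma)=\sum_{j\ne i}J_{ij}\sigma_j$. We check that

$$\mathbb E\max_\sigma\sum_iU_i(\sigma)^2\le CN. \tag{11}$$

By symmetry, it is enough to treat $\tilde U_i=\sum_{j>i}J_{ij}\sigma_j$. Let $L_i$ be the number of jumps involved in $\tilde U_i$, and $V_i$ the sum of their squares. We use the convention $0/0=0$.

Condition on the positions and absolute values of all jumps. For fixed $\sigma$, the $\tilde U_i$ are then independent Rademacher sums, and $\mathbb E\exp(\tilde U_i^2/(4V_i))\le\sqrt2$. Bounding the maximum of the exponentials by their sum over $\sigma$ and using Jensen's inequality,

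$$\mathbb E\max_\sigma\sum_i\tilde U_i^2/V_i\le4\log(2^N2^{N/2})\le CN.$$

Since $\tilde U_i^2\le L_iV_i$ and $\mathbb EV_i\le2$, we have

$$\tilde U_i^2\le3\tilde U_i^2/V_i+(V_i-\mathbb EV_i)^2L_i.$$

By the Mecke formula, the last term has mean at most $2m_4(\nu)(2\nu(\mathbb R)+1)\le C$. This proves (11).

*Step 2.* Let $\mathbb E_0$ denote expectation given the couplings between the spins $3,\dots,n$. Let $X'_1,\dots,X'_{20}$ be independent copies of $X_1$, and let $X'$ be their sum. We show that

$$\mathbb E_0M(2X)\le\mathbb E_0M(X'). \tag{12}$$

For each endpoint $j$, the field $2X$ has jumps $2z\sigma_j$ with intensity $2\nu(dz)/n$, while $X'$ has jumps $z\sigma_j$ with intensity $20\nu(dz)/n$.

Adding $\pm w\sigma_j$ with a uniform sign to any field increases $M$, on average, by

$$(2\beta)^{-1}\log(1+v\sinh^2\beta w),$$

where $v\in[0,1]$ does not depend on $w$. For $|x|\le1$ we have $\sinh^22x\le10\sinh^2x$, whence

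$$\log(1+v\sinh^22x)\le10\log(1+v\sinh^2x).$$

Interpolating linearly between the two intensities, as in Lemma 5, gives (12).

*Step 3.* Regard $X'_1,\dots,X'_{20}$ as the fields on twenty new spins with no mutual couplings. Let $\langle\cdot\rangle'$ be the Gibbs average of the resulting system. By Jensen's inequality,

$$0\le M(X')\le\beta^{-1}\log\Big\langle\prod_a2\cosh\beta X'_a\Big\rangle_0\le20\log2+\sum_a\langle|X'_a|\rangle'.$$

This system is that of Step 1, conditioned on the absence of jumps between twenty given spins. That event has probability at least $1/2$ for large $n$. By exchangeability and (11), $\mathbb E\langle(X'_a)^2\rangle'\le C$. So (12) yields $\mathbb E[(\mathbb E_0M(2X))^2]\le C$.

Finally, adding a jump $z$ to $X$ changes $M(2X)$ by at most $2|z|$. By the Poincaré inequality for Poisson measures [12, Chapter 18], the variance of $M(2X)$ under $\mathbb E_0$ is at most $8$. $\square$

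**Lemma 11.** *For all $\xi\ne0$, we have $S_{n,\nu}(\xi)\le C(\xi^{-2}+\beta^{-2})+C\epsilon^2(1+\xi^2)$.*

*Proof.* We apply Stein's method of exchangeable pairs to the characteristic function $\varphi$. We work conditionally on $\mathcal G$, so that $X=\sum_l\varepsilon_lz_l\sigma_{u_l}$. Let $V=\sum_lz_l^2$.

*Step 1.* Write $M(X)=\beta^{-1}\log\langle e^{\beta\tau X}\rangle_0$, where $\tau$ is an additional uniform spin. Let $\langle\cdot\rangle_*$ be the average tilted by $e^{\beta\tau X}$, and set

$$y_l=\varepsilon_l\langle\tau\sigma_{u_l}\rangle_*,\qquad U=\sum_lz_ly_l,\qquad\chi=\mathbb E[U\mid\mathcal G].$$

The function $\lambda\mapsto M(\lambda X)$ is convex and even, it vanishes at $0$, and its derivative at $1$ is $U$. Hence $0\le U\le M(2X)$, and Lemma 10 gives $\mathbb E[\chi^2]\le C$.

*Step 2.* Flipping $\varepsilon_l$ changes $M(X)$ by

$$D_l=\beta^{-1}\log(\cosh2\beta z_l-y_l\sinh2\beta z_l)=:-2z_ly_l+R_l.$$

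As a function of $y_l$, the term $R_l$ vanishes at $\pm1$. Its second derivative is at most $-c\beta z_l^2$, because $\beta z_l\le1$. Thus $R_l\ge c\beta z_l^2(1-y_l^2)\ge0$. Since also $|D_l|\le2z_l$,

$$0\le4z_l^2-D_l^2\le4z_l^2(1-y_l^2)+4z_lR_l\le CR_l/\beta. \tag{13}$$

The flip preserves the conditional law of the signs, so $\mathbb E[D_l\mid\mathcal G]=0$. Summing over $l$,

$$\mathbb E\Big[\sum_lR_l\,\Big|\,\mathcal G\Big]=2\chi. \tag{14}$$

*Step 3.* For the same reason,

$$\mathbb E\Big[e^{i\eta M(X)}\sum_l(e^{i\eta D_l}-1)\,\Big|\,\mathcal G\Big]=0.$$

Expand $e^{i\eta D_l}$ to second order, with a remainder bounded by $C|\eta|^3\epsilon z_l^2$. Using $\sum_lD_l=-2U+\sum_lR_l$, then (13) and (14), we get

$$2\eta^2V|\varphi(\eta)|\le4|\eta|\chi+C\eta^2\chi/\beta+C|\eta|^3\epsilon V.$$

On the event $\{V\ge1\}$, this gives

$$|\varphi(\eta)|\le C\chi\,(|\eta|^{-1}+\beta^{-1})+C\epsilon|\eta|.$$

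We have $\mathbb EV=2(n-2)/n\ge3/2$ and $\mathrm{Var}\,V\le2\epsilon^2$, so that $\mathbb P(V<1)\le8\epsilon^2$. The claim follows from Lemma 7 and Step 1. $\square$

### 7.3. Conclusion

*Proof of Theorem 4 (iii).* Since $e(\mu_\epsilon)\ge0$, we may assume that $\epsilon<1/4$. Set $\beta=\epsilon^{-1/2}>2$ and $\epsilon_j=2^{-j}\epsilon$.

The halving of $\mu_{\epsilon_j}$ is $\mu_{\epsilon_{j+1}}$, and $m_4(\mu_{\epsilon_j})=\epsilon_j^2$. Every convex combination $\nu$ of these two measures satisfies the assumptions of Subsection 7.2, with $\epsilon_j$ in place of $\epsilon$. By Lemma 11, for $n$ large,

$$\int K(\xi/\beta)\,\xi^2S_{n,\nu}(\xi)\,d\xi\le C\beta+C\epsilon_j^2\beta^5\le C\beta.$$

Proposition 8 and (9) then give

$$f(\beta,\mu_{\epsilon_{j+1}})-f(\beta,\mu_{\epsilon_j})\le C\beta\epsilon_j^2.$$

Summing over $j$ and using (10) and Proposition 9,

$$f(\beta,\mu_\epsilon)\ge f_{SK}(\beta)-C\beta\epsilon^2\ge P_*-C\beta\epsilon^2.$$

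On the other hand, part (i) and Proposition 9 give $f(\beta/2,\mu_\epsilon)\le P_*+C\beta^{-3}$.

The free energy is a convex function of the temperature $1/\beta$, with value $e(\mu_\epsilon)$ at $0$. Therefore

$$e(\mu_\epsilon)\ge2f(\beta,\mu_\epsilon)-f(\beta/2,\mu_\epsilon)\ge P_*-C(\beta\epsilon^2+\beta^{-3})\ge P_*-C\epsilon^{3/2}.\qquad\square$$

*Proof of Theorem 2.* Let $\epsilon=d^{-1/2}$. Multiplying all jumps by $\epsilon$ turns $\frac d2(\delta_{-1}+\delta_1)$ into $\mu_\epsilon$. So Theorem 1 reads

$$\mathrm{mc}(d)=\frac d4+\frac{\sqrt d}2\,e(\mu_\epsilon).$$

The bound for all $d>0$ follows from Theorem 4 (i). For $d\ge1$, parts (ii) and (iii) give

$$c\,d^{-1}\le P_*-e(\mu_\epsilon)\le C\,d^{-3/4},$$

and we multiply by $\sqrt d/2$. $\square$

## REFERENCES

[1] A. Auffinger, W.-K. Chen, *On properties of Parisi measures*, Probab. Theory Related Fields 161 (2015), 817–850.

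[2] M. Bayati, D. Gamarnik, P. Tetali, *Combinatorial approach to the interpolation method and scaling limits in sparse random graphs*, Ann. Probab. 41 (2013), 4080–4115.

[3] P. Carmona, Y. Hu, *Universality in Sherrington-Kirkpatrick's spin glass model*, Ann. Inst. H. Poincaré Probab. Statist. 42 (2006), 215–222.

[4] P. Contucci, S. Dommers, C. Giardinà, S. Starr, *Antiferromagnetic Potts model on the Erdős-Rényi random graph*, Comm. Math. Phys. 323 (2013), 517–554.

[5] D. Coppersmith, D. Gamarnik, M. Hajiaghayi, G. Sorkin, *Random MAX SAT, random MAX CUT, and their phase transitions*, Random Structures Algorithms 24 (2004), 502–545.

[6] A. Dembo, A. Montanari, S. Sen, *Extremal cuts of sparse random graphs*, Ann. Probab. 45 (2017), 1190–1217.

[7] N. Fournier, *Simulation and approximation of Lévy-driven stochastic differential equations*, ESAIM Probab. Stat. 15 (2011), 233–248.

[8] S. Franz, M. Leone, *Replica bounds for optimization problems and diluted spin systems*, J. Stat. Phys. 111 (2003), 535–564.

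[9] Y. Goldschmidt, C. De Dominicis, *Replica symmetry breaking in the spin-glass model on lattices with finite connectivity: application to graph partitioning*, Phys. Rev. B 41 (1990), 2184.

[10] F. Guerra, F. L. Toninelli, *The high temperature region of the Viana-Bray diluted spin glass model*, J. Stat. Phys. 115 (2004), 531–555.

[11] A. Jagannath, I. Tobasco, *Some properties of the phase diagram for mixed p-spin glasses*, Probab. Theory Related Fields 167 (2017), 615–672.

[12] G. Last, M. Penrose, *Lectures on the Poisson process*, Cambridge University Press, 2018.

[13] D. Panchenko, *On differentiability of the Parisi formula*, Electron. Commun. Probab. 13 (2008), 241–247.

[14] D. Panchenko, *On the K-sat model with large number of clauses*, Random Structures Algorithms 52 (2018), 536–542.

[15] G. Parisi, F. Tria, *Spin glasses on Bethe lattices for large coordination number*, Eur. Phys. J. B 30 (2002), 533–541.

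[16] E. Rio, *Upper bounds for minimal distances in the central limit theorem*, Ann. Inst. H. Poincaré Probab. Statist. 45 (2009), 802–817.

[17] S. Starr, B. Vermesi, *Some observations for mean-field spin glass models*, Lett. Math. Phys. 83 (2008), 281–303.

[18] M. Talagrand, *The Parisi formula*, Ann. of Math. 163 (2006), 221–263.

[19] D. J. Thouless, P. W. Anderson, R. G. Palmer, *Solution of 'Solvable model of a spin glass'*, Philos. Mag. 35 (1977), 593–601.

[20] L. Zdeborová, S. Boettcher, *A conjecture on the maximum cut and bisection width in random regular graphs*, J. Stat. Mech. (2010), P02020.
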